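\documentclass[11pt,leqno]{article}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}

\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title{The prime tuples conjecture up to a bounded displacement}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The theorem of Maynard \cite{May} and Tao, which followed Zhang's proof \cite{Zha} of bounded gaps between primes, provides for every $m$ integers $h_1<\dots<h_m$ such that $n+h_1,\dots,n+h_m$ are simultaneously prime for infinitely many $n$. As in \cite{GKKL}, we call $(h_1,\dots,h_m)$ a \emph{Dickson tuple} in this case. The prime tuples conjecture \cite{Dic} predicts that a tuple has this property whenever it is \emph{admissible}, that is, whenever it misses a residue class modulo every prime.

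The Maynard--Tao theorem finds its $m$ primes among exponentially many candidates, and it does not say which ones they are. Dickson tuples have positive lower density (\cite{May}, \cite{GKKL}), but to our knowledge it has remained open for every $m\ge3$ whether one of them lies near each prescribed tuple. A typical instance is whether there is a Dickson triple within a bounded distance of $(0,d,2d)$ for every $d$.

For $m=2$ the question was answered by Pintz \cite[Theorem 2]{Pin1}. He showed that, with an ineffective constant $C$, every interval $[a,a+C]$, $a\ge0$, contains a number which is infinitely often a difference of consecutive primes. For larger $m$ the closest result is due to Banks, Freiberg and Maynard \cite[Theorem 4.3]{BFM}: if a suitably large admissible set is split into $8m-7$ equal parts, then infinitely many of its translates contain primes in at least $m$ parts. The proportion $1/8$ was raised to about $1/4$ in \cite{Pin2} and \cite{Mer}, but the successful parts cannot be chosen in advance.

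We settle the question for all $m$, unconditionally.

\begin{theorem}\label{th:1}
For every $m\ge2$ there is a constant $C=C(m)$ such that for arbitrary integers $a_1<\dots<a_m$ there exists a Dickson tuple $(h_1,\dots,h_m)$ with
\begin{equation}
a_i\le h_i\le a_i+C\qquad(1\le i\le m).
\end{equation}
\end{theorem}

\begin{rema}
The point is that $C$ does not depend on the $a_i$. Some displacement is unavoidable, since $(a_1,\dots,a_m)$ need not be admissible. As in the case $m=2$, the constant is ineffective. An effective substitute is given in Section~\ref{sec:5}.
\end{rema}

Let $\cP=\{p_n\}_{n=1}^\infty$ be the set of primes and $d_n=p_{n+1}-p_n$. The comparison of two neighbouring gaps goes back to Erd\H os and Tur\'an \cite{ET}. Erd\H os conjectured that $0$ and $\infty$ are limit points of $d_{n+1}/d_n$, and this was proved in \cite{Pin1}. We can prescribe both gaps independently, with a bounded additive error.

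\begin{theorem}\label{th:2}
There is an absolute constant $C$ such that for all integers $a,b\ge0$ the inequalities
\begin{equation}
|d_n-a|\le C,\qquad |d_{n+1}-b|\le C
\end{equation}
hold simultaneously for infinitely many $n$.
\end{theorem}

Both theorems are contained in a result on strings of consecutive primes. Call a set of positive integers \emph{$A$-thin} if it has $O(x(\log x)^{-A})$ elements up to $x$, where the implied constant may depend on the set. A set which is not $A$-thin is, in particular, infinite.

\begin{theorem}\label{th:3}
For every $m\ge2$ there is a constant $C=C(m)$ with the following property. Let $0\le a_1\le\dots\le a_m$ be integers and let $1\le j\le m$. Then there is a set of integers $\cK=\cK_1\cup\dots\cup\cK_m$ such that

{\rm (i)} $\emptyset\ne\cK_i\subset[a_i,a_i+C]$ for all $i$, and $\max\cK_i<\min\cK_{i+1}$ for $i<m$;

{\rm (ii)} $|\cK_j|=1$;

{\rm (iii)} the set of those $n$ for which $n+\cK$ is a string of consecutive primes is not $C$-thin.
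\end{theorem}

To obtain Theorem~\ref{th:1}, translate the tuple so that $a_1=0$ and pick any $h_i\in\cK_i$. For Theorem~\ref{th:2}, take $m=3$, $j=2$ and $(a_1,a_2,a_3)=(0,a,a+b)$, and consider the gaps on the two sides of the prime in $n+\cK_2$.

Our analytic tool is the sieve of Goldston, Pintz and Y{\i}ld{\i}r{\i}m \cite{GPY}, in the multidimensional form of \cite{May} and \cite{Pol}. About the distribution of primes we use only the Bombieri--Vinogradov theorem. The new ingredient is a descent which passes from a positive proportion of the prescribed intervals to all of them.

\section{A multiplicative analogue}

Dickson stated his conjecture for distinct linear forms $g_in+h_i$ with integer coefficients and $g_i>0$. Such a set of forms is called admissible if its product has no fixed prime divisor. In Theorem~\ref{th:1} the leading coefficients are equal to $1$ and the constant terms are prescribed. Our method works equally well when the two exchange roles. The forms $a_in+1$ are always admissible, and for them we obtain the conjecture up to bounded multipliers.

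\begin{theorem}\label{th:4}
For every $m\ge2$ there is a constant $C=C(m)$ with the following property. For arbitrary positive integers $a_1,\dots,a_m$ there are positive integers $u_1,\dots,u_m\le C$ such that the set of those $n$ for which
\begin{equation}
u_1a_1n+1,\ \dots,\ u_ma_mn+1
\end{equation}
are distinct primes is not $C$-thin.
\end{theorem}

\section{Proof of Theorem~\ref{th:3}}\label{sec:3}

We shall attach to a weighted system of blocks of integers its \emph{value}. Roughly, this is the largest total weight of blocks which frequently contain exactly one prime each after a common translation. The sieve shows that the value is never below
\begin{equation}
\delta:=1/150.
\end{equation}
On the other hand, suppose that $(a_1,\dots,a_m)$ is a counterexample to the theorem, and place copies of a given system near the points $a_i$. Apart from a thin set of translations, no copy does better than the value of the given system, while some copy contributes nothing. Hence the new system has a smaller value, and this cannot happen too many times. Counterexamples at rapidly increasing scales were also used by Pintz \cite{Pin1} for $m=2$, and the iteration is in the spirit of the density increment arguments of additive combinatorics.

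We begin with the sieve. In Lemmas~\ref{lem:1}--\ref{lem:3} we let $x\to\infty$. The forms, the smooth functions and their number are fixed, and implied constants may depend on them. We write $\tau(n)$ for the divisor function, $\chi_{\cP}$ for the characteristic function of the primes, and
\begin{equation}
W:=\prod_{p\le\log\log\log x}p,\qquad B:=\frac{\varphi(W)}W\log x .
\end{equation}
For smooth compactly supported functions $F,G:[0,\infty)\to\mathbb R$ put
\begin{equation}
\lambda_F(n):=\sum_{d\mid n}\mu(d)F\Bigl(\frac{\log d}{\log x}\Bigr),\qquad
\langle F,G\rangle:=\int_0^\infty F'(t)G'(t)\,dt .
\end{equation}
The following is a case of Lemma 4.1 of \cite{Pol}, in the numbering of the arXiv version.

\begin{lemma}\label{lem:1}
Let $F_i,G_i$ $(1\le i\le K)$ be smooth compactly supported functions on $[0,\infty)$. Then
\begin{equation}
\sum\prod_{i=1}^K\frac{\mu(d_i)\mu(e_i)}{[d_i,e_i]}
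F_i\Bigl(\frac{\log d_i}{\log x}\Bigr)G_i\Bigl(\frac{\log e_i}{\log x}\Bigr)
=\Bigl(\prod_{i=1}^K\langle F_i,G_i\rangle+o(1)\Bigr)B^{-K},
\end{equation}
where the sum is over all positive integers $d_i,e_i$ for which $[d_1,e_1],\dots,[d_K,e_K],W$ are pairwise coprime. The same holds with $\varphi([d_i,e_i])$ in the denominators.
\end{lemma}

Let $L_i(n)=g_in+h_i$ $(1\le i\le K$, $K\ge2)$ be an admissible set of distinct forms with $g_i>0$. Choose a class $b\bmod W$ with $(L_i(b),W)=1$ for all $i$. Let $\sum^*$ denote summation over $x<n\le2x$, $n\equiv b\pmod W$, and put
\begin{equation}
M:=\frac{x}{WB^K}.
\end{equation}
The next lemma is proved in \cite{Pol} for $g_i=1$. We repeat the short deduction because we need general forms.

\begin{lemma}\label{lem:2}
Suppose that $F_i$ and $G_i$ are supported in $[0,s_i]$ and $[0,s_i']$, where $\kappa:=\sum_i(s_i+s_i')<1/2$. Then
\begin{equation}\label{eq:A}
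{\sum}^*\prod_{i=1}^K\lambda_{F_i}(L_i(n))\lambda_{G_i}(L_i(n))
=\Bigl(\prod_{i=1}^K\langle F_i,G_i\rangle+o(1)\Bigr)M .
\end{equation}
If the functions are given only for $i\ge2$, and satisfy the same condition, then
\begin{equation}\label{eq:B}
{\sum}^*\chi_{\cP}(L_1(n))\prod_{i=2}^K\lambda_{F_i}(L_i(n))\lambda_{G_i}(L_i(n))
=\Bigl(\prod_{i=2}^K\langle F_i,G_i\rangle+o(1)\Bigr)M .
\end{equation}
\end{lemma}

\begin{proof}
Admissibility gives $(g_i,h_i)=1$, so $g_ih_{i'}-g_{i'}h_i\ne0$ for $i\ne i'$. For large $x$ all prime factors of these determinants and of the $g_i$ divide $W$. Hence for $n\equiv b\pmod W$ the numbers $L_1(n),\dots,L_K(n),W$ are pairwise coprime.

Expand the divisor sums in \eqref{eq:A}. Only the systems $(d_i,e_i)$ allowed in Lemma~\ref{lem:1} contribute, and at most $x^\kappa$ of them have non-zero coefficients. Each confines $n$ to exactly one class modulo $q=W\prod_i[d_i,e_i]$, and this class has $x/q+O(1)$ elements in $(x,2x]$. Thus \eqref{eq:A} follows from Lemma~\ref{lem:1}.

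In \eqref{eq:B} we have $q=W\prod_{i\ge2}[d_i,e_i]\le Wx^\kappa$. The number $L_1(n)$ runs through one reduced class modulo $g_1q$ in the interval $(L_1(x),L_1(2x)]$. This interval contains $X\sim g_1x/\log x$ primes, and
\[
\varphi(g_1q)=g_1\varphi(W)\prod_{i\ge2}\varphi([d_i,e_i]).
\]
By Lemma~\ref{lem:1} the main terms $X/\varphi(g_1q)$ give the right-hand side of \eqref{eq:B}. Let $E(q)\ll x/\varphi(q)$ be the largest error over the reduced classes modulo $g_1q$. Each $q$ occurs at most $\tau(q)^{2K}$ times, so by Cauchy's inequality and the Bombieri--Vinogradov theorem the total error is
\[
\ll\Bigl(x\sum_{q\le x}\frac{\tau(q)^{4K}}{\varphi(q)}\Bigr)^{1/2}
\Bigl(\sum_{q\le Wx^\kappa}E(q)\Bigr)^{1/2}\ll_A\frac x{(\log x)^A}
\]
for every $A$. This is $o(M)$.
\end{proof}

We next apply the second moment argument of Banks, Freiberg and Maynard \cite{BFM}, in a form which allows arbitrary weights on the blocks. As in Tao and Ziegler \cite{TZ}, the sieve weight is a product over the blocks.

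\begin{lemma}\label{lem:3}
Let $r\ge1$, $k\ge16^r$ and $K=rk$. Let $L_{l,i}$ $(1\le l\le r$, $1\le i\le k)$ be an admissible set of distinct forms with positive leading coefficients, and put $Z_l(n):=\sum_{i}\chi_{\cP}(L_{l,i}(n))$. Let $\omega_1,\dots,\omega_r\ge0$ have sum $1$. Then for all large $x$ at least $x(\log x)^{-18^K}$ integers $n\in(x,2x]$ satisfy
\begin{equation}\label{eq:score}
\sum_{l:\,Z_l(n)=1}\omega_l\ge\delta .
\end{equation}
\end{lemma}

\begin{proof}
Fix a smooth $\psi\ge0$ supported in $(1/2,1)$ with $\int\psi^2=1$ and $\beta:=\int\psi\ge3^{-1/2}$. This is possible because the normalized characteristic function of the interval has integral $2^{-1/2}$. Put $\theta:=1/(10r)$ and $s:=4r$, and define $\gamma,\rho>0$ by
\begin{equation}\label{eq:gamma}
k\gamma^2=\frac1{36},\qquad \gamma=s\beta\rho^{1/2}.
\end{equation}
For $1\le\nu\le s$ let
\begin{equation}
\pi_\nu:=\frac{2^{-\nu}}{1-2^{-s}},\qquad T_\nu:=\frac\rho{\pi_\nu},\qquad
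F_\nu(t):=T_\nu^{-1/2}\int_t^\infty\psi(u/T_\nu)\,du .
\end{equation}
The function $F_\nu$ is supported in $[0,T_\nu]$. Since $T_{\nu+1}=2T_\nu$, the derivatives $F_\nu'$ have disjoint supports, and
\begin{equation}\label{eq:orth}
\langle F_\nu,F_\nu\rangle=1,\qquad \langle F_\nu,F_{\nu'}\rangle=0\ \ (\nu\ne\nu'),\qquad
\pi_\nu^{1/2}F_\nu(0)=\gamma/s .
\end{equation}
Regard $\nu_1,\dots,\nu_k$ as independent random variables, each taking the value $\nu$ with probability $\pi_\nu$. Since $2^s\le k$, we have
\begin{equation}\label{eq:mean}
\mathbb E\sum_{i=1}^kT_{\nu_i}=ks\rho=\frac1{36\beta^2s}\le\frac\theta4,\qquad
T_\nu\le2^s\rho\le\frac\theta4 .
\end{equation}
Let $\cV$ be the set of $(\nu_1,\dots,\nu_k)$ with $\sum_iT_{\nu_i}\le\theta$, and let $I$ be its probability. Markov's inequality gives $3/4\le I\le1$. Our sieve weight is
\begin{equation}
w(n):=\prod_{l=1}^r\Lambda_l(n)^2,\qquad
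\Lambda_l(n):=\sum_{(\nu_1,\dots,\nu_k)\in\cV}\ \prod_{i=1}^k\pi_{\nu_i}^{1/2}\lambda_{F_{\nu_i}}(L_{l,i}(n)).
\end{equation}
In every term of the expansion of $w(n)$ the supports have total length at most $2r\theta=1/5$. By \eqref{eq:A} and \eqref{eq:orth},
\begin{equation}\label{eq:m0}
{\sum}^*w(n)=(I^r+o(1))M .
\end{equation}

If $L_{l,1}(n)$ is prime, then $\lambda_{F_\nu}(L_{l,1}(n))=F_\nu(0)$ for every $\nu$. In this case
\[
\Lambda_l(n)=\sum_{\nu_2,\dots,\nu_k}c(\nu_2,\dots,\nu_k)\prod_{i=2}^k\pi_{\nu_i}^{1/2}\lambda_{F_{\nu_i}}(L_{l,i}(n)),
\]
where $c$ is $\gamma/s$ times the number of $\nu_1$ with $(\nu_1,\dots,\nu_k)\in\cV$. By \eqref{eq:mean} we have $c=\gamma$ whenever $\sum_{i\ge2}T_{\nu_i}\le\theta/2$, and this event has probability at least $1/2$. Therefore \eqref{eq:B} gives
\begin{equation}\label{eq:m1}
{\sum}^*\chi_{\cP}(L_{l,1}(n))w(n)=\bigl(I^{r-1}\,\mathbb E(c^2)+o(1)\bigr)M
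\ge\Bigl(\frac{\gamma^2}2I^{r-1}+o(1)\Bigr)M .
\end{equation}

If both $L_{l,1}(n)$ and $L_{l,2}(n)$ are prime, then in the same way $\Lambda_l(n)$ equals a sum over $\nu_3,\dots,\nu_k$ with coefficients in $[0,\gamma^2]$, which vanish unless $\sum_{i\ge3}T_{\nu_i}\le\theta$. After substituting this sum for $\Lambda_l(n)$ we use the inequality
\[
\chi_{\cP}(L_{l,2}(n))\le\lambda_G(L_{l,2}(n))^2,
\]
where $G$ is smooth and supported in $[0,1/8]$, with $G(0)=1$ and $\langle G,G\rangle\le9$. (Such a $G$ is obtained by smoothing $\max(1-8t,0)$.) Since $1/5+1/4<1/2$, we may again apply \eqref{eq:B}, and we find
\begin{equation}\label{eq:m2}
{\sum}^*\chi_{\cP}(L_{l,1}(n))\chi_{\cP}(L_{l,2}(n))w(n)\le\bigl(9\gamma^4I^{r-1}+o(1)\bigr)M .
\end{equation}

By symmetry, \eqref{eq:m1} and \eqref{eq:m2} hold for every form and every pair of distinct forms in the $l$-th block. For an integer $Z\ge0$ the expression $Z-Z(Z-1)$ equals $1$ if $Z=1$ and is non-positive otherwise. By \eqref{eq:gamma} we have $k\gamma^2/2-9k^2\gamma^4=1/144$. Using \eqref{eq:m0} and $I\le1$, we conclude that for every $l$
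\begin{equation}
\sideset{}{^*}\sum_{Z_l(n)=1}w(n)\ge\Bigl(\frac{I^{r-1}}{144}+o(1)\Bigr)M
\ge\Bigl(\frac1{144}+o(1)\Bigr){\sum}^*w(n).
\end{equation}
Multiply by $\omega_l$ and sum over $l$. The left-hand side of \eqref{eq:score} is at most $1$, and $\delta<1/144$, so the integers satisfying \eqref{eq:score} have total weight $\gg M$. Finally,
\[
{\sum}^*w(n)^2\ll\sum_{l,i}\ \sum_{x<n\le2x}\tau(L_{l,i}(n))^{4K}\ll x(\log x)^{16^K-1}.
\]
By Cauchy's inequality the number of these integers is $\gg xW^{-2}(\log x)^{1-2K-16^K}$. The lemma follows, as $W^2=o(\log x)$ and $2K+16^K\le18^K$.
\end{proof}

We turn to the descent. Translates and finite unions of $A$-thin sets are $A$-thin, and an $A$-thin set is $A'$-thin for every $A'\le A$.

Let $N$ be a positive integer. A \emph{system $\cS$ of order $N$} consists of pairwise disjoint sets $\cB_1,\dots,\cB_r$ of non-negative integers, called blocks, and weights $\omega_1,\dots,\omega_r>0$ with sum $1$. All blocks have the same size $k$. Writing $\cH=\cB_1\cup\dots\cup\cB_r$ and $K=rk$, we require
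\begin{equation}\label{eq:order}
k\ge16^{Nr},\qquad P(\cS):=\prod_{p\le NK}p\ \text{ divides every }h\in\cH .
\end{equation}
The order is regarded as part of the system, and we put $A(\cS):=20^{NK}$.

A positive integer $n$ is \emph{clean} for $\cS$ if every prime in $[n+\min\cH,\,n+\max\cH]$ belongs to $n+\cH$. For clean $n$ define
\begin{equation}
\sigma_{\cS}(n):=\sum_{l:\,|(n+\cB_l)\cap\cP|=1}\omega_l ,
\end{equation}
and let $\sigma_{\cS}(n):=0$ for all other $n$. This function takes finitely many values, all in $[0,1]$. The \emph{value} $v(\cS)$ is the largest $t$ for which $\{n:\sigma_{\cS}(n)=t\}$ is not $A(\cS)$-thin. Thus
\begin{equation}\label{eq:upper}
\{n:\ \sigma_{\cS}(n)>v(\cS)\}\ \text{ is $A(\cS)$-thin.}
\end{equation}

\begin{lemma}\label{lem:4}
Every system satisfies $v(\cS)\ge\delta$.
\end{lemma}

\begin{proof}
We remove the unwanted primes by congruences, as in \cite{BFT}. To each integer $h'\in[\min\cH,\max\cH]$ outside $\cH$ assign its own prime $q_{h'}>\max\cH$. Let $Q$ be the product of these primes, and choose $n_0$ with $n_0\equiv-h'\pmod{q_{h'}}$ for all $h'$. Then $n=Qt+n_0$ is clean for all large $t$.

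The forms $Qt+n_0+h$ $(h\in\cH)$ are admissible. Indeed, modulo $q_{h'}$ they take the non-zero values $h-h'$. If $p\nmid Q$, then $Qt+n_0$ runs through all classes modulo $p$, while $\cH$ misses a class: this is trivial for $p>K$ and follows from \eqref{eq:order} for $p\le K$.

By Lemma~\ref{lem:3} the set $\{n:\sigma_{\cS}(n)\ge\delta\}$ is not $20^K$-thin, and hence it is not $A(\cS)$-thin.
\end{proof}

Fix $m\ge2$. For a system $\cS$ put
\begin{equation}\label{eq:C}
D(\cS):=\max\cH+P(\cS),\qquad C(\cS):=\max\{mD(\cS),\,A(\cS)\}.
\end{equation}

\begin{lemma}\label{lem:5}
Let $\cS$ be a system of order $mN$. Suppose that for some integers $0\le a_1\le\dots\le a_m$ and some $j$ no set $\cK$ satisfies {\rm(i)--(iii)} of Theorem~\ref{th:3} with $C=C(\cS)$. Then there is a system $\cS'$ of order $N$, with all elements in $[0,a_m+C(\cS)]$, such that
\begin{equation}\label{eq:drop}
v(\cS')\le v(\cS)-\frac{\delta^2}{2m}.
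\end{equation}
\end{lemma}

\begin{proof}
Write $P,D,A,C,v$ for the quantities belonging to $\cS$, and put
\begin{equation}
\eta:=\frac\delta{2m},\qquad b_i:=P\Bigl\lceil\frac{a_i}P\Bigr\rceil+(i-1)D\quad(1\le i\le m).
\end{equation}
The $b_i$ are multiples of $P$, and
\begin{equation}\label{eq:sep}
b_{i+1}-b_i>\max\cH,\qquad b_i+\cH\subset[a_i,a_i+mD]\subset[a_i,a_i+C].
\end{equation}
Let $\cS'$ consist of the blocks $b_i+\cB_l$ $(i\ne j$, $1\le l\le r)$, with weights $(1-\eta)\omega_l/(m-1)$, together with the single block $b_j+\cB_1$, with weight $\eta$. These blocks are disjoint by \eqref{eq:sep}. There are at most $mr$ of them, so their union $\cH'$ has at most $mK$ elements. As $\cS$ has order $mN$, it follows that $\cS'$ is a system of order $N$ and that $A(\cS')\le A$.

Let $n$ be clean for $\cS'$. By \eqref{eq:sep}, $n+b_i$ is then clean for $\cS$ for every $i\ne j$. Hence
\begin{equation}\label{eq:split}
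\sigma_{\cS'}(n)=\eta\,\xi(n)+\frac{1-\eta}{m-1}\sum_{i\ne j}\sigma_{\cS}(n+b_i),
\end{equation}
where $\xi(n)=1$ if $n+b_j+\cB_1$ contains exactly one prime, and $\xi(n)=0$ otherwise.

Let $\cE_1$ be the set of those $n$, clean for $\cS'$, for which $\xi(n)=1$ and $\sigma_{\cS}(n+b_i)>0$ for all $i\ne j$. For such an $n$ the sets
\[
\cK=\{h\in\cH':\ n+h\in\cP\},\qquad \cK_i=\cK\cap(b_i+\cH)
\]
satisfy (i) and (ii), and $n+\cK$ is a string of consecutive primes. There are finitely many possibilities for $\cK$, and by hypothesis (iii) fails for each of them. So $\cE_1$ is $C$-thin, and therefore $A$-thin.

Let $\cE_2$ be the set of those $n$ for which $\sigma_{\cS}(n+b_i)>v$ for some $i$. By \eqref{eq:upper} this set is $A$-thin as well. Consequently $\cE_1\cup\cE_2$ is $A(\cS')$-thin, and it suffices to prove that
\begin{equation}\label{eq:goal}
\sigma_{\cS'}(n)\le v-\eta\delta\qquad(n\notin\cE_1\cup\cE_2).
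\end{equation}
Recall that $v\ge\delta$ by Lemma~\ref{lem:4}. If $n$ is not clean for $\cS'$, then \eqref{eq:goal} is trivial. If $n$ is clean and $\xi(n)=0$, then \eqref{eq:split} gives
\[
\sigma_{\cS'}(n)\le(1-\eta)v\le v-\eta\delta .
\]
In the remaining case one of the terms $\sigma_{\cS}(n+b_i)$, $i\ne j$, vanishes, because $n\notin\cE_1$. Then
\[
\sigma_{\cS'}(n)\le\eta+\frac{m-2}{m-1}\,v\le v+\eta-\frac\delta{m-1}\le v-\eta .
\]
This proves \eqref{eq:goal}, and with it \eqref{eq:drop}.
\end{proof}

We can now finish the proof of Theorem~\ref{th:3}. Put
\begin{equation}
R:=\frac{2m}{\delta^2}=45000\,m,\qquad N_0:=m^R,\qquad k:=16^{N_0},\qquad P_0:=\prod_{p\le N_0k}p .
\end{equation}
The single block $\{P_0,2P_0,\dots,kP_0\}$, with weight $1$, is a system $\cS_0$ of order $N_0$. Suppose that the assertion of the theorem fails for every value of $C$. Then Lemma~\ref{lem:5} can be applied $R$ times in succession, each time with a counterexample for the current constant $C(\cS_\nu)$. It produces systems $\cS_\nu$ of order $m^{R-\nu}$ for $1\le\nu\le R$, and
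\begin{equation}
v(\cS_R)\le v(\cS_0)-\frac{R\delta^2}{2m}\le0 .
\end{equation}
This contradicts Lemma~\ref{lem:4}, and Theorem~\ref{th:3} follows.

\section{Proof of Theorem~\ref{th:4}}

We replace translations by dilations. In this section a system of order $N$ consists of $r$ pairwise disjoint blocks $\cB_l$, each containing $k\ge16^{Nr}$ positive integers, with positive weights $\omega_l$ of sum $1$. No divisibility condition is imposed. We keep the notation $\cH$, $K$ and $A(\cS)=20^{NK}$.

Let $\sigma_{\cS}(n)$ be the total weight of the blocks $\cB_l$ for which exactly one of the numbers $hn+1$, $h\in\cB_l$, is prime. Define $v(\cS)$ from this function as before, so that \eqref{eq:upper} remains valid. The forms $hn+1$ are admissible, and Lemma~\ref{lem:3} gives at once
\begin{equation}\label{eq:multlow}
v(\cS)\ge\delta .
\end{equation}

Let $\cS$ have order $mN$, and suppose that $a_1,\dots,a_m$ is a counterexample to Theorem~\ref{th:4} for the constant
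\begin{equation}
C=\max\{mK^2\max\cH,\ A(\cS)\}.
\end{equation}
Choose successively positive integers $t_1,\dots,t_m\le mK^2$ such that, with $b_i=t_ia_i$, the sets $b_i\cH$ are pairwise disjoint. This is possible, since at the $i$-th step at most $(i-1)K^2$ values of $t_i$ are excluded. The blocks $b_i\cB_l$, with weights $\omega_l/m$, form a system $\cS'$ of order $N$. We have $A(\cS')=A(\cS)$ and
\begin{equation}\label{eq:multsplit}
\sigma_{\cS'}(n)=\frac1m\sum_{i=1}^m\sigma_{\cS}(b_in).
\end{equation}

If all terms in \eqref{eq:multsplit} are positive, there are $h_i\in\cH$ such that the numbers $u_ia_in+1$, where $u_i=t_ih_i\le C$, are distinct primes. By the choice of the $a_i$, these $n$ lie in a finite union of $C$-thin sets. Further, for fixed $b_i$ the set $\{n:\sigma_{\cS}(b_in)>v(\cS)\}$ is $A(\cS)$-thin by \eqref{eq:upper}. Thus, outside an $A(\cS')$-thin set, one term in \eqref{eq:multsplit} vanishes and the others are at most $v(\cS)$. It follows that
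\begin{equation}
v(\cS')\le\Bigl(1-\frac1m\Bigr)v(\cS)\le v(\cS)-\frac\delta m .
\end{equation}
If the theorem failed for every $C$, we could start from the single block $\{1,\dots,16^{N_0}\}$, of order $N_0=m^{150m}$, and perform this step $150m$ times. The last system would contradict \eqref{eq:multlow}. This completes the proof of Theorem~\ref{th:4}.

\section{Concluding remarks}\label{sec:5}

For $m=2$, Theorem~\ref{th:1} can be deduced from the bare statement that every large admissible set contains a Dickson pair, as in \cite{Pin1}. For $m\ge3$ the corresponding statement of Maynard and Tao is not enough. To see this, call a triple $x<y<z$ \emph{balanced} if
\[
\frac12\le\frac{z-y}{y-x}\le2 .
\]
Five integers $x_1<\dots<x_5$ cannot have all their triples balanced. Indeed, the triples $(x_1,x_i,x_{i+1})$ would give $x_5-x_1\ge(3/2)^3(x_2-x_1)$, and then $(x_1,x_2,x_5)$ would not be balanced. By Ramsey's theorem, every sufficiently large set of integers therefore contains $m$ elements with no balanced triple. So the Maynard--Tao statement by itself does not even produce one balanced Dickson triple. What we used in addition is that the constant $\delta$ in Lemma~\ref{lem:3} does not depend on the number of blocks.

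In Theorem~\ref{th:3} only one of the intervals is guaranteed to contain exactly one prime. The reason is visible in \eqref{eq:split}. A full copy of $\cS$ frequently attains its value but rarely exceeds it, so it cannot compensate for a failure elsewhere. Two single blocks, however, could compensate for each other. Accordingly, we do not obtain the analogue of Theorem~\ref{th:2} for three neighbouring gaps.

Finally, the constant in Theorem~\ref{th:3} is ineffective because we have no bound for the counterexamples used in the descent. The number of steps is explicit, and this leads to the following effective statement.

\begin{theorem}\label{th:5}
Let $m\ge2$ and let $g:\mathbb N\to\mathbb N$ be an increasing computable function. There is an effectively computable $C_1(m,g)$ such that, for some positive integer $C\le C_1(m,g)$, the conclusion of Theorem~\ref{th:3} holds for all $j$ and all integers $0\le a_1\le\dots\le a_m\le g(C)$.
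\end{theorem}

\begin{proof}
Start from the system $\cS_0$ of Section~\ref{sec:3}. As long as there is a counterexample for the constant $C(\cS_\nu)$ with $a_m\le g(C(\cS_\nu))$, use it in Lemma~\ref{lem:5} to construct $\cS_{\nu+1}$. The elements of $\cS_{\nu+1}$ are then at most $g(C(\cS_\nu))+C(\cS_\nu)$, and their number is at most $m^{\nu+1}k$. By \eqref{eq:C} and induction, all the numbers $C(\cS_\nu)$ are effectively bounded. Lemma~\ref{lem:4} shows that the process stops at some $\nu<R$, and we take $C=C(\cS_\nu)$.
\end{proof}

For example, let $U$ be a positive integer, $g(C)=UC$ and $\lambda=UC$. Given real numbers $0\le\alpha_1<\dots<\alpha_m\le1$, the choice $a_i=\lceil\alpha_i\lambda\rceil$ yields a Dickson tuple with
\begin{equation}
\Bigl|\frac{h_i}\lambda-\alpha_i\Bigr|\le\frac2U\qquad(1\le i\le m).
\end{equation}
Thus all shapes are approximated to a given accuracy by Dickson tuples at one common scale $\lambda$, which is effectively bounded in terms of $m$ and $U$.

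\end{document}
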